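\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\dx}{\,{\rm d}x}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\hh}{\mathtt{h}}
\newcommand{\FF}{\mathcal F}
\newcommand{\FFb}{\overline{\mathcal F}}
\newcommand{\data}{\mathtt{data}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}

\title[Schauder theory by translations]{Nonuniformly elliptic Schauder theory\\ by translations}
\author{Claude}
\date{Autonomous unpublished manuscript}
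\subjclass[2020]{49N60, 35J60}
\keywords{Schauder estimates, nonuniform ellipticity, $(p,q)$-growth, translations}

\begin{document}

\begin{abstract}
We give a short proof of the Schauder estimates of De Filippis and Mingione for nonuniformly elliptic functionals and equations. The gradient bound comes from comparing a solution with its own translates, and holds in the sharp range $q/p<1+\alpha/n$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}

In this paper we prove, by an elementary argument, the theorem of De Filippis \& Mingione \cite{DM} that nonuniformly elliptic problems with H\"older continuous coefficients have solutions with locally H\"older continuous gradient. The model case is
\begin{equation}\label{model}
w\mapsto\int_\Omega \mathfrak c(x)F(Dw)\dx,\qquad 0<\nu\le \mathfrak c(\cdot)\in C^{0,\alpha}(\Omega),
\end{equation}
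where $|z|^{p-2}\mathbb I\lesssim \partial_{zz}F(z)\lesssim |z|^{q-2}\mathbb I$ for $|z|\ge1$. These are the $(p,q)$-growth conditions of Marcellini \cite{M1,M2}. A single a priori estimate covers \eqref{model} and the other settings of \cite[Theorems 1--6]{DM}: relaxed functionals, functionals with no Euler--Lagrange equation, Lorentz data, and equations with no variational structure.\footnote{Theorems and sections of \cite{DM} are numbered as in the arXiv version of January 2022.}

For $p=q$ the theory is classical \cite{GG1,GG2,Li,Ma}. One freezes the coefficients and transfers to $u$ the decay estimates of the frozen problem. For $p<q$ this still works once $Du$ is known to be bounded, so the difficulty lies in the gradient bound. In \cite{DM} it is proved for \eqref{model} when $q/p\le 1+\alpha^2/(5n^2)$. That proof solves frozen problems on a lattice of small balls and applies Lipschitz and Bernstein type estimates to each of them. The pieces are assembled into a fractional Caccioppoli inequality, which is then iterated by means of nonlinear potentials. The same authors later reached
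\begin{equation}\label{sharp}
\frac qp<1+\frac\alpha n
\end{equation}
in \cite{DM2}, by adding a Moser iteration in Besov spaces and the refined autonomous estimates of Bella \& Sch\"affner \cite{BS}. The threshold in \eqref{sharp} cannot be raised \cite{ELM,FMM}. As far as we know, the available proofs all follow this scheme; see the survey \cite{De} and the recent paper \cite{DDH}.

Our proof of the gradient bound involves no frozen problem, no regularity theorem for autonomous problems, no fractional space and no potential. It has three steps.
\begin{itemize}
\item We compare $u$ with the translate $u(\cdot+te)$ on the set where the difference quotient $[u(x+te)-u(x)]/t$ exceeds a given level. On this set $Du(x+te)-Du(x)$ is small on average (Lemma \ref{trans}). Localization is achieved by tilting the level instead of multiplying by a cut-off function. For this reason the upper bound on $\partial_{zz}F$ is not used.
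\item The difference quotient is the average of $D_eu$ on the segment from $x$ to $x+te$. If $D_eu(x)$ exceeds the level, we lengthen the segment until the average drops to that level. Up to that time the first step applies. This gives the pointwise inequality \eqref{trace}.
\item Integrating that inequality shows that a small increase of the level halves the measure of the superlevel sets. The increments are summable (Lemma \ref{iter}).
\end{itemize}
Condition \eqref{sharp} then has a plain meaning. If $|Du|$ has a peak of height $M$, these steps show that $|Du|\gtrsim M$ on average on a set of measure about $M^{-n(q-p)/\alpha}$. Thus $M^{p-n(q-p)/\alpha}\lesssim\int|Du|^p\dx$, and the exponent is positive exactly under \eqref{sharp}. The complete argument is in Sections \ref{secit} and \ref{secap}, where the deepest tool is the Sobolev inequality in $W^{1,1}(\R^n)$. The rest is approximation and classical uniformly elliptic theory.

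Several ingredients have a history. Comparison with translates is the basis of the Hilbert--Haar theory for autonomous functionals \cite[Chapter 1]{Gi}, \cite{MT}, and additive localization is customary in the method of Ishii \& Lions \cite{IL}. Powers of finite differences are used as test functions in \cite{BLS,DM2}. Estimating finite differences of $Du$ from minimality alone goes back to Kristensen \& Mingione \cite{KM}. The stopping time is that of F.~Riesz's rising sun lemma. The iteration is De Giorgi's, with variable increments as in Kilpel\"ainen \& Mal\'y \cite{KMa}, and is written through maximal rearrangements in the spirit of \cite{BDS}. From \cite{DM} we keep the idea of normalizing by $\|Du\|_{L^\infty}$ and tracking its powers, as well as the penalized approximation scheme. What we add is the combination of the three steps above.

\section{Results}

\subsection{Basic notation}
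Throughout, $\Omega\subset\R^n$ is open and bounded, $n\ge2$, and
$$1<p\le q,\qquad 0<\alpha\le1,\qquad 0\le\gamma\le q,\qquad 0<\nu\le L,\qquad 0\le\mu\le1 .$$
We write $\data=(n,p,q,\alpha,\gamma,\nu,L)$ and $H(z)=\mu^2+|z|^2$. A vector field $a\in C^0(\R^n,\R^n)\cap C^1(\R^n\setminus\{0\},\R^n)$ is called \emph{$(p,q)$-elliptic} if, for all $z\neq0$ and $\xi\in\R^n$,
\begin{equation}\label{ell}
\begin{cases}
\,|a(z)|\le L(1+|z|)^{q-1}\\
\,\partial a(z)\xi\cdot\xi\ge\nu H(z)^{(p-2)/2}|\xi|^2\\
\,|\partial a(z)|\le L\,\omega(z),\qquad \omega(z):=H(z)^{(p-2)/2}+H(z)^{(q-2)/2}.
\end{cases}
\end{equation}
We shall use the exponents
\begin{equation}\label{exps}
\bar q:=\max\{q,\gamma+\alpha\},\quad \kappa:=p-\frac n\alpha(\bar q-p),\quad m:=\max\{p,2\},\quad \ell:=\frac{m}{2(m-\alpha)} .
\end{equation}
Our gap condition is
\begin{equation}\label{gap}
\frac{\bar q}{p}<1+\frac\alpha n,\qquad\text{that is,}\qquad\kappa>0 .
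\end{equation}
It reduces to \eqref{sharp} when $\gamma+\alpha\le q$, in particular when $\gamma=0$.

\subsection{Functionals}
Consider
$$\FF(w,\Omega):=\int_\Omega[F(x,w,Dw)+\hh(x,w)]\dx$$
with Carath\'eodory functions $F$ and $\hh$. Put $\tilde F(x,y,z):=F(x,y,z)-F(x,0,0)$. We assume that, for all values of the variables,
\begin{equation}\label{assF}
\begin{cases}
\,\nu|z|^p\le F(x,y,z)\le L(1+|z|)^q\\
\,F(x,y,\cdot)\in C^1(\R^n),\ \text{and $\partial_zF(x,y,\cdot)$ is $(p,q)$-elliptic}\\
\,|\tilde F(x_1,y_1,z)-\tilde F(x_2,y_2,z)|\\
\qquad\le L|x_1-x_2|^\alpha(1+|z|)^q+L|y_1-y_2|^\alpha(1+|z|)^\gamma ,
\end{cases}
\end{equation}
and that, for a.e.\ $x$ and all $y_1,y_2$,
\begin{equation}\label{assh}
\begin{cases}
\,|\hh(x,y_1)-\hh(x,y_2)|\le f(x)|y_1-y_2|^\alpha\\
\,f\in L(n/\alpha,\ell)(\Omega),\qquad \hh(\cdot,0)\in L^1(\Omega).
\end{cases}
\end{equation}
The Lorentz space $L(n/\alpha,\ell)$ is recalled in Section \ref{further}. For \eqref{model} one takes $\gamma=0$ and $\hh=f=0$. As in \cite{DM}, $u\in W^{1,1}_{\loc}(\Omega)$ is a \emph{minimizer} if, for each ball $B\Subset\Omega$, the function $F(\cdot,u,Du)$ is integrable on $B$ and $u$ minimizes $\FF(\cdot,B)$ in $u+W^{1,1}_0(B)$.

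\begin{theorem}\label{t1}
Assume \eqref{gap}--\eqref{assh}, and suppose that
\begin{equation}\label{G}
G(z)\le F(x,y,z)\le c_*(G(z)+1)
\end{equation}
for a convex function $G\ge0$ and a constant $c_*$. If $u$ is a minimizer of $\FF$, then
\begin{equation}\label{est1}
\|Du\|_{L^\infty(B_\varrho)}\le c\left(\frac1{(r-\varrho)^n}\int_{B_r}F(x,u,Du)\dx\right)^{1/\kappa}+c\|f\|_{n/\alpha,\ell;B_r}^{1/(p-\alpha)}+c
\end{equation}
for all concentric balls $B_\varrho\Subset B_r\Subset\Omega$ with $r\le1$, where $c=c(\data)$. If $f\in L^{\mathfrak q}_{\loc}(\Omega)$ for some $\mathfrak q>n/\alpha$, and in particular if $\hh=0$, then $Du$ is locally H\"older continuous.
\end{theorem}

\subsection{Relaxed functionals}
To dispense with \eqref{G}, set
$$\FFb(w,\Omega):=\inf\Big\{\liminf_j\FF(w_j,\Omega)\ :\ w_j\in W^{1,q}(\Omega),\ w_j\rightharpoonup w\text{ in }W^{1,p}(\Omega)\Big\}.$$
A \emph{relaxed minimizer} is a function $u\in W^{1,p}(\Omega)$ with $\FFb(u,\Omega)<\infty$ that minimizes $\FFb(\cdot,\Omega)$ in $u+W^{1,p}_0(\Omega)$.

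\begin{theorem}\label{t2}
Assume \eqref{gap}--\eqref{assh}. Let $\Omega$ be a Lipschitz domain, let $u$ be a relaxed minimizer, and put $\mathcal E:=\FFb(u,\Omega)-\int_\Omega\hh(x,u)\dx$. Then
\begin{equation}\label{est2}
\|Du\|_{L^\infty(\Omega_0)}\le c\,(d^{-n}\mathcal E)^{1/\kappa}+c\|f\|_{n/\alpha,\ell;\Omega}^{1/(p-\alpha)}+c
\end{equation}
for every open set $\Omega_0\Subset\Omega$, where $d:=\min\{1,\dist(\Omega_0,\partial\Omega)\}$ and $c=c(\data)$. If $f\in L^{\mathfrak q}_{\loc}(\Omega)$ for some $\mathfrak q>n/\alpha$, then $Du$ is locally H\"older continuous.
\end{theorem}

\begin{corollary}\label{c1}
Theorem \ref{t1} remains true if \eqref{G} is replaced by the assumption that $\FFb(u,B)=\FF(u,B)$ for every ball $B\Subset\Omega$.
\end{corollary}

\subsection{Equations}
Let $A\colon\Omega\times\R^n\to\R^n$ satisfy
\begin{equation}\label{assA}
\begin{cases}
\,A(x,\cdot)\text{ is $(p,q)$-elliptic for every }x\in\Omega\\
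\,|A(x_1,z)-A(x_2,z)|\le L|x_1-x_2|^\alpha(1+|z|)^{q-1}.
\end{cases}
\end{equation}
No symmetry of $\partial_zA$ is required. For equations we always set $\gamma=0$ and $f=0$.

\begin{theorem}\label{t3}
Assume \eqref{sharp} and \eqref{assA}, and let $u_0\in W^{1,p(q-1)/(p-1)}(\Omega)$. Then $\diver A(x,Du)=0$ has a distributional solution $u\in u_0+W^{1,p}_0(\Omega)$ whose gradient is locally H\"older continuous and satisfies \eqref{est2} with
$$\mathcal E:=\int_\Omega(1+|Du_0|)^{\frac{p(q-1)}{p-1}}\dx .$$
\end{theorem}

\subsection{The theorems of De Filippis and Mingione}
Here is how \cite[Theorems 1--6]{DM} follow, together with their estimates. In each case one only has to adjust $\nu$ and $L$. For integrands, \eqref{ell}$_1$ is a consequence of convexity and $q$-growth.
\begin{itemize}
\item \cite[Theorem 2]{DM} concerns \eqref{model}. Apply Theorem \ref{t1} with $\gamma=0$, $\hh=0$, $G=\nu F$.
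\item \cite[Theorem 4, Corollary 3]{DM} concern integrands $F(x,z)$ such that $\partial_zF$ satisfies \eqref{assA}. Integrating \eqref{assA}$_2$ from $0$ to $z$ gives \eqref{assF}$_3$ with $\gamma=0$. Apply Theorem \ref{t2} and Corollary \ref{c1}.
\item \cite[Theorem 6]{DM} is contained in Theorem \ref{t3}.
\item \cite[Theorems 1 and 5]{DM} concern integrands $F(z)+\mathtt g(x,y,z)+\hh(x,y)$, where $\mathtt g\ge0$ is convex in $z$, has $p$-growth, and $\gamma+\alpha<p$. Apply Theorem \ref{t1} with $G=F$ and $\bar q=q$. The number $\ell$ is the Lorentz exponent of \cite[Theorem 5]{DM}, and it exceeds the exponent $1/2$ of \cite[Theorem 1]{DM}.
\item \cite[Theorem 3]{DM} concerns $\mathfrak c(x,y)F(z)+\hh(x,y)$ with $p>n$. Apply Theorem \ref{t1} with $\gamma=q$ and $G=\nu F$. Now \eqref{gap} reads $q/p<1+(1-n/p)\alpha/n$, whereas \cite{DM} requires $q/p\le1+(1-n/p)\alpha^2/(5n^2)$. See also Remark \ref{rem}.
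\end{itemize}
In the first four cases the gap conditions of \cite{DM} imply $q/p\le1+\alpha/(5n)$, hence \eqref{gap}. We do not revisit the optimal H\"older exponents in the nondegenerate case, which \cite[Section 10]{DM} deduces from these theorems by classical arguments.

\begin{remark}[Borderline data]\label{rem}
The H\"older continuity assertion in \cite[Theorem 3]{DM} has to be read with $f\in L^{\mathfrak q}_{\loc}$, $\mathfrak q>n/\alpha$, as in the argument of \cite[Section 6.4]{DM} to which its proof refers. Indeed, take $F(z)=(1+|z|^2)^{p/2}$ and $u(x)=x_1|\log|x||^{-3}$ in $B_{1/2}(0)$. Then $f_0:=\diver\partial F(Du)$ is $O(|x|^{-1}|\log|x||^{-4})$, so it belongs to $L(n,1/2)$. By convexity $u$ minimizes $\int[F(Dw)+f_0w]\dx$, but $Du$ is not H\"older continuous.
\end{remark}

\section{Preliminary facts}

\subsection{Further notation and elementary inequalities}\label{further}
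The letter $c$ denotes a constant that may change from line to line. For a measurable $\phi\ge0$ on $\R^n$ and $\sigma>0$, let
$$\phi^{**}(\sigma):=\sup_{|S|=\sigma}\frac1\sigma\int_S\phi\dx .$$
This is the average on $(0,\sigma)$ of the decreasing rearrangement of $\phi$. It is non-increasing, it tends to $\|\phi\|_{L^\infty}$ as $\sigma\to0$, and it is at most $\sigma^{-1/p}\|\phi\|_{L^p}$. Since $n/\alpha>1$, an equivalent quasinorm on $L(n/\alpha,\ell)(U)$ is given by
$$\|f\|_{n/\alpha,\ell;U}^\ell:=\int_0^\infty\big[\sigma^{\alpha/n}(|f|\one_U)^{**}(\sigma)\big]^\ell\,\frac{\dd\sigma}{\sigma}.$$
Recall that $L(n/\alpha,\ell)\subset L^{n/\alpha}$. By H\"older's inequality, for measurable $S\subset\Omega$,
\begin{equation}\label{hcont}
\int_S|\hh(x,w)-\hh(x,w')|\dx\le c(\Omega)\|f\|_{L^{n/\alpha}(S)}\|w-w'\|^\alpha_{L^{n/(n-1)}(\Omega)} .
\end{equation}
On a Lipschitz domain $W^{1,p}$ embeds compactly in $L^{n/(n-1)}$, so the term containing $\hh$ is sequentially weakly continuous on $W^{1,p}$. The term containing $F$ is sequentially weakly lower semicontinuous, because $F\geq0$ is convex in $z$ \cite[Theorem 4.5]{Gi}. Hence $\FF\le\FFb$.

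For $s>1$ put $W_s(z,z'):=(\mu+|z|+|z'|)^{s-2}|z-z'|^2$, with $W_s(z,z)=0$. If $\partial a(z)\xi\cdot\xi\ge\nu H(z)^{(s-2)/2}|\xi|^2$, integration along the segment from $z$ to $z'$ gives the standard inequalities
\begin{align}
W_s(z,z')&\le c\,[a(z')-a(z)]\cdot(z'-z),\label{mon}\\
W_s(z,z')&\le c\,[\Phi(z')-\Phi(z)-a(z)\cdot(z'-z)]\qquad\text{if }a=\partial\Phi,\label{conv}
\end{align}
with $c=c(s,\nu)$. Let $\bar z=(z+z')/2$. Adding \eqref{conv} for the pairs $(\bar z,z)$ and $(\bar z,z')$ yields
\begin{equation}\label{mid}
W_s(z,z')\le c\,[\Phi(z)+\Phi(z')-2\Phi(\bar z)] .
\end{equation}

We treat functionals and equations together. Given a ball $B\Subset\Omega$, we call $u\in W^{1,q}(B)$ an \emph{energy solution in $B$} in either of two cases:
\begin{itemize}
\item \eqref{assF}--\eqref{assh} hold and $u$ minimizes $\FF(\cdot,B)$ in $u+W^{1,q}_0(B)$;
\item \eqref{assA} holds and $\int_BA(x,Du)\cdot D\varphi\dx=0$ for all $\varphi\in W^{1,q}_0(B)$.
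\end{itemize}
In the first case, replacing $F$ by $\tilde F$ does not affect minimality.

\subsection{Uniformly elliptic problems}
We quote two classical results. Neither is used in Sections \ref{secit} and \ref{secap}.
\begin{itemize}
\item[(GG)] (Giaquinta \& Giusti \cite{GG1}, \cite[Theorem 7.6]{Gi}.) Suppose that a Carath\'eodory integrand lies between $|z|^q/c-c(1+|y|)$ and $c(1+|y|+|z|^q)$. Then its local minimizers in $W^{1,q}$ are locally H\"older continuous.
\item[(L)] (Lieberman \cite[Section 5]{Li}; see also \cite[Section 4]{An}.) Let $a$ be continuous on $\R^n$ and $C^1$ away from the origin, with $\partial a(z)\xi\cdot\xi\ge\omega(z)|\xi|^2/\Lambda$ and $|\partial a(z)|\le\Lambda\omega(z)$. If $v\in W^{1,q}(B_r)$ solves $\diver a(Dv)=0$, then for $\varrho\le r/2$
$$\sup_{B_{r/2}}|Dv|+\Big(\frac r\varrho\Big)^{\beta_0}\osc_{B_\varrho}Dv\le c\left(r^{-n}\int_{B_r}(1+|Dv|)^q\dx\right)^{1/q},$$
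where $c$ and $\beta_0\in(0,1)$ depend on $n,p,q,\Lambda$.
\end{itemize}
In (L) the same weight $\omega$ appears in both bounds, so the equation is uniformly elliptic. To reach this situation, fix a smooth non-decreasing $\eta$ with $\eta=0$ on $[0,1]$ and $\eta=1$ on $[2,\infty)$, and define
$$\Gamma_N(z):=\int_0^{|z|}\eta(s/N)\,s^{q-1}\dd s,\qquad N\ge1 .$$
This function is smooth and convex, vanishes for $|z|\le N$, and is non-increasing in $N$. With $c=c(n,q)$ it satisfies
$$\Gamma_N\le|z|^q,\qquad|\partial\Gamma_N|\le|z|^{q-1},\qquad|\partial^2\Gamma_N|\le cH^{(q-2)/2},$$
and $\partial^2\Gamma_N\ge c^{-1}H^{(q-2)/2}\mathbb I$ for $|z|\ge2N$. Hence $F+\Gamma_N$ and $A+\partial\Gamma_N$ satisfy \eqref{assF} and \eqref{assA} with constants independent of $N$. Moreover, if $a$ is $(p,q)$-elliptic, then $a+\partial\Gamma_N$ satisfies the assumptions of (L) with $\Lambda=\Lambda(\data,N)$, and
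\begin{equation}\label{coer}
[a(z)+\partial\Gamma_N(z)]\cdot z\ge|z|^q/2-c(\data,N).
\end{equation}
The next lemma is the usual freezing argument \cite{GG2,Ma}. We include the proof because $\hh$ is only measurable in $x$.

\begin{lemma}\label{classical}
Let $u$ be an energy solution in $B$ for $F+\Gamma_N$ in place of $F$, or for $A+\partial\Gamma_N$ in place of $A$. In the first case assume also that $u\in C^{0,\beta_1}(B)$ and $f\in L^{\mathfrak q}(B)$, where $\beta_1\le1$, $\mathfrak q\le\infty$ and $\alpha\beta_1>n/\mathfrak q$. Then $\|Du\|_{C^{0,\beta}(B/2)}\le c$. The constants $\beta>0$ and $c$ depend only on $\data,N,B,\beta_1,\mathfrak q$ and on upper bounds for $\|Du\|_{L^q(B)}$, $[u]_{C^{0,\beta_1}(B)}$ and $\|f\|_{L^{\mathfrak q}(B)}$.
\end{lemma}

\begin{proof}
Let $B_r=B_r(x_0)\subset B$ with $x_0\in B/2$ and $r\le1$, and put $I(r):=\int_{B_r}(1+|Du|)^q\dx$. In the first case set $\Phi:=\tilde F(x_0,u(x_0),\cdot)+\Gamma_N$ and $a:=\partial\Phi$. In the second set $a:=A(x_0,\cdot)+\partial\Gamma_N$. Let $v\in u+W^{1,q}_0(B_r)$ solve $\diver a(Dv)=0$. Testing with $u-v$ and using \eqref{coer} gives $\int_{B_r}|Dv|^q\dx\le cI(r)$.

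Put $J:=\int_{B_r}W_q(Du,Dv)\dx$. For equations, \eqref{mon} and \eqref{assA} give
$$J\le c\int_{B_r}[A(x_0,Du)-A(x,Du)]\cdot(Du-Dv)\dx\le cr^\alpha I(r).$$
For functionals, the maximum principle gives $|v-u(x_0)|\le cr^{\beta_1}$. By \eqref{conv}, the minimality of $u$, \eqref{assF}$_3$ and \eqref{assh},
\begin{align*}
J\le c\int_{B_r}[\Phi(Du)-\Phi(Dv)]\dx&\le cr^{\alpha\beta_1}\Big(I(r)+\int_{B_r}f\dx\Big)\\
&\le cr^{\alpha\beta_1-n/\mathfrak q}I(r).
\end{align*}
In both cases, using H\"older's inequality if $q<2$, we get $\int_{B_r}|Du-Dv|^q\dx\le cr^\eps I(r)$ for some $\eps>0$. Together with (L), this yields for $\varrho\le r/2$
\begin{align}
I(\varrho)&\le c\,[(\varrho/r)^n+r^\eps]\,I(r),\label{morrey}\\
\varrho^{-n}\int_{B_\varrho}|Du-(Du)_{B_\varrho}|^q\dx&\le c\,[(\varrho/r)^{q\beta_0}+(r/\varrho)^nr^\eps]\,r^{-n}I(r),\label{camp}
\end{align}
where $(Du)_{B_\varrho}$ is the average on $B_\varrho$. Given $\delta\in(0,1)$, choose $\vartheta\le1/2$ with $2c\vartheta^\delta\le1$. Then \eqref{morrey} gives $I(\vartheta r)\le\vartheta^{n-\delta}I(r)$ whenever $r^\eps\le\vartheta^n$, and so $I(r)\le c_\delta r^{n-\delta}$. Take $\varrho=r^{1+\eps/(2n)}/2$ and $\delta$ small. The right-hand side of \eqref{camp} is then at most a constant times a positive power of $\varrho$, and Campanato's criterion applies.
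\end{proof}

\section{Averages on segments and an iteration}\label{secit}

This section is about real functions only. Fix a unit vector $e$. For $g\in C^0(\R^n)$ put $g_0:=g$ and, for $t>0$,
\begin{equation}\label{avg}
g_t(x):=\frac1t\int_0^tg(x+se)\dd s,\qquad\text{so that}\qquad tD_eg_t(x)=g(x+te)-g(x).
\end{equation}
With $m$ and $\ell$ as in \eqref{exps}, define $\theta\in(0,1/2]$ by
\begin{equation}\label{theta}
\frac1\theta:=2+\alpha-\frac{2\alpha}m=\alpha+\frac1\ell .
\end{equation}

\begin{lemma}\label{iter}
Let $g\in C^0(\R^n)$ tend to $-\infty$ at infinity, and let $g_t$ be Lipschitz for every $t>0$. Let $K>0$ and $0\le\phi\in L(n/\alpha,\ell)(\R^n)$. Assume that for all $t>0$ and $k\ge0$, with $E:=\{g_t>k\}$,
\begin{multline}\label{hyp}
\int_E|tDg_t|^m\dx+\int_{E\cap\{g>k\}}|tDg_t|^2\dx\\
\le t^\alpha K|E|+t^\alpha\int_E[\phi(x)+\phi(x+te)](g_t-k)^\alpha\dx .
\end{multline}
Then, for every $\sigma>0$ and with $c=c(n,m,\alpha)$,
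\begin{equation}\label{sup}
\sup g\le(g_+)^{**}(\sigma)+c\,(K\sigma^{\alpha/n})^\theta+c\|\phi\|^\ell_{n/\alpha,\ell;\R^n}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: a pointwise inequality.} We claim that for all $T>0$ and $k\geq0$
\begin{equation}\label{trace}
(g-k)_+\le(g_T-k)_++\int_0^T\one_{\{g_t>k\}\cap\{g>k\}}\,|D_eg_t|\dd t .
\end{equation}
Let $g(x)>k$. The function $t\mapsto g_t(x)$ is continuous on $[0,T]$. Let $\tau>0$ be the first time at which it equals $k$, and let $\tau=T$ if there is no such time. Then $g_t(x)>k$ for $t<\tau$, and $g_\tau(x)-k\le(g_T(x)-k)_+$. Moreover, by \eqref{avg},
$$g(x)-g_\tau(x)=\frac1\tau\int_0^\tau[g(x)-g(x+te)]\dd t\le\int_0^\tau|D_eg_t(x)|\dd t .$$
Adding the last two inequalities gives \eqref{trace}.

\smallskip
\emph{Step 2: the levels.} For $j\ge0$ set
$$\sigma_j:=2^{-j}\sigma,\qquad r_j:=\sigma_j^{1/n},\qquad k_j:=(g_+)^{**}(\sigma_j),\qquad d_j:=k_{j+1}-k_j\ge0 .$$
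Then $\sup g_+=k_0+\sum_jd_j$. In particular the series converges, and we have to bound its sum. We use two facts:
\begin{equation}\label{levels}
|\{g_t>k_j\}|\le\sigma_j\quad\text{for all }t>0,\qquad d_j\le\frac2{\sigma_j}\int_{\R^n}(g-k_j)_+\dx .
\end{equation}
For the first, if $|S|=\sigma_j$ then $\int_Sg_t\dx=\frac1t\int_0^t\int_{S+se}g\dx\dd s\le\sigma_jk_j$, so $S$ cannot be contained in $\{g_t>k_j\}$. For the second, average the inequality $g_+\le k_j+(g-k_j)_+$ over sets of measure $\sigma_j/2$.

We next show that, for $k=k_j$, the right-hand side of \eqref{hyp} is at most
\begin{equation}\label{P}
\sigma_j\Big(\frac t{r_j}\Big)^\alpha P_j,\qquad P_j:=Kr_j^\alpha+2\sum_{i\ge j}2^{-(i-j)(1-\alpha/n)}d_i^\alpha b_i,
\end{equation}
where $b_i:=r_i^\alpha\phi^{**}(\sigma_i)$. The term containing $K$ is covered by \eqref{levels}. For the other one, $g_t\le\sup g$ and $\alpha\le1$ give
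$$(g_t-k_j)_+^\alpha\le\sum_{i\ge j}d_i^\alpha\one_{\{g_t>k_i\}} .$$
By \eqref{levels}, the integral over $\{g_t>k_i\}$ of $\phi$, or of a translate of $\phi$, is at most $\sigma_i\phi^{**}(\sigma_i)$. This proves the bound \eqref{P}. Since $\phi^{**}$ is non-increasing, we have $\sum_ib_i^\ell\le c\|\phi\|^\ell_{n/\alpha,\ell;\R^n}$. In particular $0<P_j<\infty$.

\smallskip
\emph{Step 3: the increments.} Integrate \eqref{trace} with $k=k_j$ and $T=\lambda r_j$, where $\lambda>0$. The function $(g_T-k_j)_+$ has compact support and is positive on a set of measure at most $\sigma_j$. The Sobolev inequality and \eqref{levels} therefore give
$$\sigma_jd_j\le cr_j\int_{\{g_T>k_j\}}|Dg_T|\dx+2\int_0^T\int_{\{g_t>k_j\}\cap\{g>k_j\}}|Dg_t|\dx\dd t .$$
By H\"older's inequality, \eqref{hyp}, \eqref{levels} and \eqref{P},
\begin{align*}
d_j&\le \frac c\lambda(\lambda^\alpha P_j)^{1/m}+2\int_0^T\big[(t/r_j)^\alpha P_j\big]^{1/2}\,\frac{\dd t}t\\
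&=\frac c\lambda(\lambda^\alpha P_j)^{1/m}+\frac4\alpha(\lambda^\alpha P_j)^{1/2}.
\end{align*}
Choose $\lambda=P_j^{\theta(2/m-1)}$. Then $\lambda^\alpha P_j=P_j^{2\theta}$ by \eqref{theta}, and hence
$$d_j\le cP_j^\theta .$$
If $\phi=0$, then $P_j=K\sigma^{\alpha/n}2^{-j\alpha/n}$ and summing over $j$ proves \eqref{sup}. In general we use $\theta\le1$ and $\alpha<n$, exchange the order of summation, and obtain
$$\sum_jd_j\le c\,(K\sigma^{\alpha/n})^\theta+c\sum_id_i^{\alpha\theta}b_i^\theta\le c\,(K\sigma^{\alpha/n})^\theta+\frac12\sum_id_i+c\sum_ib_i^\ell .$$
The last step is Young's inequality, as $\alpha\theta+\theta/\ell=1$. Absorbing $\frac12\sum_id_i$ gives \eqref{sup}.
\end{proof}

\section{Translations and the a priori estimate}\label{secap}

In this section all constants depend only on $\data$.

\begin{lemma}[Comparison with a translate]\label{trans}
Let $u$ be an energy solution in $B$ with $|Du|\le M$, where $M\ge1$. Let $t>0$ and $|e|=1$, and let $\zeta\ge0$ be a Lipschitz function with $|D\zeta|\le\delta M$, where $\delta\le3$. Assume that
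$$v(x):=\big(u(x+te)-u(x)-\zeta(x)\big)_+$$
has compact support in $B\cap(B-te)$. Then, with $E:=\{v>0\}$,
\begin{multline}\label{energy}
\int_EW_p\big(Du(x),Du(x+te)\big)\dx\\
\le c\,(t^\alpha+\delta)M^{\bar q}|E|+c\int_E[f(x)+f(x+te)]\,v^\alpha\dx .
\end{multline}
\end{lemma}

\begin{proof}
Write $x'=x+te$, $z=Du(x)$, $z'=Du(x')$ and $\bar z=(z+z')/2$. Extend $v$ by zero. Both $v$ and $v(\cdot-te)$ are Lipschitz with compact support in $B$, and $Dv=(z'-z-D\zeta)\one_E$.

\emph{Equations.} Test with $v(\cdot-te)$ and with $v$, and subtract:
$$\int_E[A(x',z')-A(x,z)]\cdot(z'-z-D\zeta)\dx=0 .$$
Dropping $D\zeta$ changes the integrand by at most $c\delta M^q$, by \eqref{ell}$_1$. Replacing $A(x',z')$ by $A(x,z')$ then changes it by at most $ct^\alpha M^q$. Now \eqref{energy} follows from \eqref{mon}.

\emph{Functionals.} Compare $u$ with $u+v/2$ and with $u-v(\cdot-te)/2$. By \eqref{assh},
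\begin{align*}
\int_E\tilde F(x,u(x),z)\dx&\le\int_E\Big[\tilde F\Big(x,u(x)+\frac v2,\bar z-\frac{D\zeta}2\Big)+f(x)v^\alpha\Big]\dx,\\
\int_E\tilde F(x',u(x'),z')\dx&\le\int_E\Big[\tilde F\Big(x',u(x')-\frac v2,\bar z+\frac{D\zeta}2\Big)+f(x')v^\alpha\Big]\dx .
\end{align*}
On $E$ we have $0<v\le u(x')-u(x)\le Mt$. So in all four occurrences of $\tilde F$ the second argument is within $Mt$ of $u(x)$, and the third has length at most $3M$. By \eqref{assF}$_3$, replacing the first two arguments by $(x,u(x))$ changes each integrand by at most $ct^\alpha(M^q+M^{\alpha+\gamma})$. Dropping $D\zeta/2$ changes it by at most $c\delta M^q$, by \eqref{ell}$_1$. Adding the two inequalities, we find that
$$\int_E\big[\tilde F(x,u(x),z)+\tilde F(x,u(x),z')-2\tilde F(x,u(x),\bar z)\big]\dx$$
is bounded by the right-hand side of \eqref{energy}. We conclude by \eqref{mid}.
\end{proof}

\begin{proposition}\label{apriori}
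Assume \eqref{gap}. Let $B_r=B_r(x_{\rm c})\Subset\Omega$ with $r\le1$, and let $u\in C^1(\overline{B_r})$ be an energy solution in $B_r$. Then
\begin{equation}\label{ap}
|Du(x_{\rm c})|\le c\left(r^{-n}\int_{B_r}|Du|^p\dx\right)^{1/\kappa}+c\|f\|^{1/(p-\alpha)}_{n/\alpha,\ell;B_r}+1 .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: choice of a point.} We may assume $|Du(x_{\rm c})|\ge1$. Let $\rho(x):=\dist(x,\partial B_r)$, and let $x_0$ maximize $\rho^n|Du|^\kappa$ on $\overline{B_r}$. Set
$$M:=2|Du(x_0)|,\qquad R:=(1-2^{-\kappa/n})\rho(x_0)/4,\qquad e:=Du(x_0)/|Du(x_0)| .$$
On $B_{4R}(x_0)$ we have $\rho\ge2^{-\kappa/n}\rho(x_0)$, hence $|Du|\le M$. Also $1\le|Du(x_{\rm c})|\le M$ and $r^n|Du(x_{\rm c})|^\kappa\le cR^nM^\kappa$. It is therefore enough to prove that
\begin{equation}\label{goal}
R^nM^\kappa\le c\int_{B_r}|Du|^p\dx\qquad\text{or}\qquad M^{p-\alpha}\le c\|f\|_{n/\alpha,\ell;B_r}.
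\end{equation}
Take $x_0$ as the origin and put $B:=B_{3R}(0)$. Compose $u$ with a smooth radial $1$-Lipschitz map $\R^n\to B_{4R}(0)$ that is the identity on $B$. This does not change $u$ in $B$, and allows us to assume that $u\in C^1(\R^n)$ and $|Du|\le M$ everywhere.

\smallskip
\emph{Step 2: verification of \eqref{hyp}.} Define
$$g(x):=\frac{D_eu(x)}M-\frac{|x|}R-\frac14 .$$
Then $g(0)=1/4$ and $g_+\le\one_B|Du|/M$. The averages \eqref{avg} are
$$g_t(x)=\frac{u(x+te)-u(x)}{Mt}-\frac{\psi_t(x)}R-\frac14,\qquad\psi_t(x):=\frac1t\int_0^t|x+se|\dd s .$$
Note that $|D\psi_t|\le1$ and $\psi_t(x)\ge\max\{|x+te/2|,\,t/4\}$. Let $k\ge0$, and suppose that $E=\{g_t>k\}$ is not empty. On $E$ we have $\psi_t<3R/4$, so $t<3R$ and $|x|,|x+te|<9R/4$. Thus Lemma \ref{trans} applies with
$$\zeta=Mt\,(\psi_t/R+1/4+k),\qquad\delta=t/R,\qquad v=Mt\,(g_t-k)_+ .$$
With $z=Du(x)$ and $z'=Du(x+te)$ we have $|tDg_t|\le|z'-z|/M+t/R$. Since $\mu,|z|,|z'|\le M$, and since $|z|\ge M/4$ on $\{g>k\}$,
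$$\Big(\frac{|z'-z|}M\Big)^m+\one_{\{g>k\}}\Big(\frac{|z'-z|}M\Big)^2\le cM^{-p}\,W_p(z,z').$$
Finally $t^\alpha$, $t/R$, $(t/R)^2$ and $(t/R)^m$ are all at most $c(t/R)^\alpha$, because $R\le1$ and $t<3R$. Dividing \eqref{energy} by $M^p$, we obtain \eqref{hyp} with
$$K=cM^{\bar q-p}R^{-\alpha},\qquad\phi=cM^{\alpha-p}f\one_B .$$

\smallskip
\emph{Step 3: conclusion.} Apply Lemma \ref{iter} with $\sigma=\eps R^nM^{\kappa-p}$. By the definition of $\kappa$ we have $K\sigma^{\alpha/n}=c\eps^{\alpha/n}$. Since $(g_+)^{**}(\sigma)\le\sigma^{-1/p}\|g_+\|_{L^p}$, we get
$$\frac14\le\left(\frac1{\eps R^nM^\kappa}\int_B|Du|^p\dx\right)^{1/p}+c\eps^{\alpha\theta/n}+c\big(M^{\alpha-p}\|f\|_{n/\alpha,\ell;B}\big)^\ell .$$
Fix $\eps=\eps(\data)$ so that the middle term equals $1/8$. One of the other two terms is then at least $1/16$, which is \eqref{goal}.
\end{proof}

\section{Theorems \ref{t1}, \ref{t2} and Corollary \ref{c1}}

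\subsection{Approximation}\label{approx}
Let $u$ be as in Theorem \ref{t2}. We may assume $\hh(\cdot,0)=0$, since subtracting $\hh(\cdot,0)$ affects neither minimality nor $\mathcal E$. By the definition of $\FFb$ and Rellich's theorem, there are $w_j\in W^{1,q}(\Omega)$ with $w_j\to u$ in $L^p\cap L^{n/(n-1)}$ and $\FF(w_j,\Omega)\to\FFb(u,\Omega)$. By \eqref{assF}$_1$ and \eqref{hcont} they are bounded in $W^{1,p}(\Omega)$, so $w_j\rightharpoonup u$. Choose $N_j\ge j$ with $\int_\Omega\Gamma_{N_j}(Dw_j)\dx\le1/j$, and set
\begin{align*}
\hh_j(x,y)&:=\one_{\{f\le j\}}(x)\,\hh(x,y)+\min\{|y-u(x)|,1\},\\
\FF_j(w)&:=\int_\Omega[F(x,w,Dw)+\Gamma_{N_j}(Dw)+\hh_j(x,w)]\dx .
\end{align*}
As in \cite[Section 6.2]{DM}, the last term in $\hh_j$ serves to single out $u$ among the minimizers. The function $\hh_j$ satisfies \eqref{assh} with the bounded datum $f_j:=\min\{f,j\}+1\le f+1$. By \eqref{hcont}, if $v_j\rightharpoonup v$ in $W^{1,p}(\Omega)$, then
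\begin{equation}\label{hj}
\int_\Omega\hh_j(x,v_j)\dx\to\int_\Omega\big[\hh(x,v)+\min\{|v-u|,1\}\big]\dx .
\end{equation}
In particular $\FF_j(w_j)\to\FFb(u,\Omega)$.

The integrand of $\FF_j$ has the growth required in (GG) and is convex in $z$. The direct method gives a minimizer $u_j$ of $\FF_j$ in $w_j+W^{1,q}_0(\Omega)$. By (GG) and Lemma \ref{classical} with $\mathfrak q=\infty$, we have $u_j\in C^1(\Omega)$. By \eqref{assF}$_1$ and \eqref{hcont},
$$\nu\|Du_j\|^p_{L^p(\Omega)}\le\FF_j(w_j)+c\|u_j\|^\alpha_{W^{1,p}(\Omega)}$$
with $c$ independent of $j$. Poincar\'e's inequality for $u_j-w_j$ then shows that $\{u_j\}$ is bounded in $W^{1,p}(\Omega)$. Along a subsequence, $u_j\rightharpoonup v\in u+W^{1,p}_0(\Omega)$. The definition of $\FFb$, \eqref{hj}, and the minimality of $u_j$ and of $u$ give
$$\FFb(v,\Omega)+\int_\Omega\min\{|v-u|,1\}\dx\le\limsup_j\FF_j(u_j)\le\FFb(u,\Omega)\le\FFb(v,\Omega).$$
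Hence $v=u$. Using \eqref{hj} once more, we conclude that
\begin{equation}\label{lim}
u_j\rightharpoonup u\ \text{ in }W^{1,p}(\Omega),\qquad\limsup_j\int_\Omega|Du_j|^p\dx\le c(\data)\,\mathcal E .
\end{equation}

\subsection{Proof of Theorem \ref{t2}}\label{end}
The structure constants of $F+\Gamma_{N_j}$ do not depend on $j$. Apply Proposition \ref{apriori} to $u_j$ on the balls $B_{d/2}(x_{\rm c})$, $x_{\rm c}\in\Omega_0$, with $f+1$ in place of $f$. Letting $j\to\infty$ and using \eqref{lim} gives \eqref{est2}.

Now let $f\in L^{\mathfrak q}_{\loc}(\Omega)$ with $\mathfrak q>n/\alpha$, and fix a ball $B\Subset\Omega$. By the same proposition there is $N\ge1$ such that $|Du_j|\le N$ in $B$ for all $j$. If $N_j\ge N$, then $\Gamma_N\ge\Gamma_{N_j}$, and both functions vanish at $Du_j$ in $B$. Therefore $u_j$ is also an energy solution in $B$ for the \emph{fixed} integrand $F+\Gamma_N$, with lower order term $\hh_j$. Lemma \ref{classical} with $\beta_1=1$ bounds $Du_j$ in $C^{0,\beta}(B/2)$, with $\beta$ and the bound independent of $j$. Hence $Du\in C^{0,\beta}(B/2)$.\qed

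\subsection{Proof of Corollary \ref{c1} and Theorem \ref{t1}}
A minimizer $u$ belongs to $W^{1,p}_{\loc}(\Omega)$ by \eqref{assF}$_1$. Let $B\Subset\Omega$ be a ball with $\FFb(u,B)=\FF(u,B)$. For $w\in u+W^{1,p}_0(B)$ we have
$$\FFb(u,B)=\FF(u,B)\le\FF(w,B)\le\FFb(w,B).$$
So Theorem \ref{t2} applies on $B$, with $\mathcal E=\int_BF(x,u,Du)\dx$. This proves Corollary \ref{c1}.

Assume now \eqref{G}, and denote mollification by a subscript $\eps$. Jensen's inequality gives
$$0\le F(x,u_\eps,Du_\eps)\le c_*\big([G(Du)]_\eps+1\big).$$
The right-hand side converges in $L^1(B)$, since $G(Du)\in L^1_{\loc}(\Omega)$. The middle term converges a.e.\ to $F(x,u,Du)$. By Vitali's theorem and \eqref{hcont}, $\FF(u_\eps,B)\to\FF(u,B)$. Thus $\FFb(u,B)=\FF(u,B)$, and Theorem \ref{t1} follows from Corollary \ref{c1}.\qed

\section{Theorem \ref{t3}}

Let $A_j:=A+\partial\Gamma_j$. This field is continuous and monotone, has growth of order $q-1$, and is coercive by \eqref{coer}. Since $p(q-1)/(p-1)\ge q$, the Browder--Minty theorem provides a solution $u_j\in u_0+W^{1,q}_0(\Omega)$ of $\diver A_j(x,Du_j)=0$. By Lemma \ref{classical}, $u_j\in C^1(\Omega)$. Testing with $u_j-u_0$ and using \eqref{mon} and \eqref{ell}$_1$, we find
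\begin{align*}
\int_\Omega W_p(Du_0,Du_j)\dx&\le-c\int_\Omega A_j(x,Du_0)\cdot(Du_j-Du_0)\dx\\
&\le c\int_\Omega(1+|Du_0|)^{q-1}(|Du_j|+|Du_0|)\dx ,
\end{align*}
with $c=c(\data)$. We have $|z'|^p\le cW_p(z,z')+c(1+|z|)^p$, as one sees by separating the case $|z'|\ge2(1+|z|)$. Young's inequality then gives $\int_\Omega|Du_j|^p\dx\le c\,\mathcal E$. So \eqref{lim} holds along a subsequence, for some $u\in u_0+W^{1,p}_0(\Omega)$, and Proposition \ref{apriori} yields \eqref{est2} as in Section \ref{end}.

Fix a ball $B\Subset\Omega$ and $N\geq1$ such that $|Du_j|\le N$ in $B$ for all $j$. For $j\ge N$ the fields $A$, $A_j$ and $A+\partial\Gamma_N$ agree at $(x,Du_j(x))$ for $x\in B$. By Lemma \ref{classical}, $\{Du_j\}_{j\ge N}$ is bounded in $C^{0,\beta}(B/2)$, and so converges to $Du$ uniformly in $B/2$. Therefore $Du\in C^{0,\beta}(B/2)$ and $\diver A(x,Du)=0$ in $B/2$. Since $B$ is arbitrary, the proof is complete.\qed

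\end{document}
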